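\documentclass[12pt]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\begin{document}
\begin{center}
{\large\bf On finitely smooth families of vector fields,\\ and the Hilbert--Arnold problem.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that the Hilbert--Arnold problem has a negative answer in every finite class of smoothness. If $r\leq 2k$, there is an open set of $k$-parameter $C^r$-families of vector fields on the sphere where a generic family contains a field with infinitely many hyperbolic limit cycles. With one more parameter, the same holds for every family from an open set in the H\"older classes, and the finiteness also fails to be prevalent. The bound $r\leq 2k$ is exact for the cycles that accumulate at a focus. For one-parameter families we obtain a complete answer: the number of limit cycles is generically bounded if and only if $r\geq 3$.
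\end{abstract}

\section{Introduction}
{\em The Hilbert--Arnold problem.}
A smooth vector field on the two-dimensional sphere may have infinitely many limit cycles. Such fields are usually regarded as infinitely degenerate, so one does not expect to meet them by varying finitely many parameters. The Hilbert--Arnold problem makes this precise: one has to prove that in a generic finite-parameter family with a compact base the number of limit cycles is uniformly bounded (see \cite{K01}).

For families with only elementary singular points this was done by Ilyashenko and Yakovenko \cite{IY95}, and explicit bounds for the cyclicity of polycycles were found by Kaloshin \cite{K03}. A solution for general $C^\infty$-families was recently given by Gulkanov \cite{G26}; it relies on the preprint \cite{O26} on the finiteness of the Hilbert numbers. For families of circle diffeomorphisms, on the other hand, the number of periodic orbits is generically unbounded near irrational rotation numbers, as shown by Shilin \cite{S26}.

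One of the questions left open in \cite[Section 9.2]{G26} is whether the finiteness holds for families of {\em finite} smoothness. In this paper we show that it does not.

\bigskip

{\em Infinitely many cycles.}
We prove (Theorem 1) that for $r\leq 2k$ a locally generic $k$-parameter $C^r$-family has a member with infinitely many hyperbolic limit cycles. Thus, the individual finiteness fails along with the uniform one. The cycles converge to a focus. The $r$-jet at a focus contains only $[(r+1)/2]$ focal values, so this number of parameters is enough to make them all vanish. The dynamics is then determined by the Taylor remainder, and the remainder of a $C^r$-generic family oscillates at infinitely many scales.

The construction is elementary. It starts with the generalized Hopf bifurcation \cite{Ta73}. The idea that many periodic orbits can be born from an orbit which is degenerate up to the order of the topology is taken from the works of Gonchenko, Shilnikov and Turaev \cite{GST93} and Kaloshin \cite{K00}. The category argument that gives nested absorbing domains for both directions of time is the one used in \cite[Theorem 3]{GT17} for elliptic orbits of reversible maps.

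\bigskip

{\em Other notions of typicality.}
One could hope to restore the finiteness by replacing residual sets with dense or prevalent ones. We show (Theorem 2) that with one extra parameter the oscillations can be kept aligned with the focus under perturbations of the family. As a result, the families with finitely many cycles are not prevalent in $C^r$, and in the H\"older classes they are not even dense.

\bigskip

{\em How much smoothness is needed.}
By Theorem 1, a positive answer for $k$ parameters requires at least $2k+1$ derivatives. This number is enough to control the cycles near foci and near closed orbits (Theorem 3). For $k=1$ it is enough on the whole sphere (Theorem 4). We do not know whether $2k+1$ derivatives suffice for $k\geq 2$, where more complicated polycycles appear.

\section{Focal values, and a pair of cycles}\label{loc}

\subsection{Spaces of families.}
Let $B$ be a compact smooth manifold of dimension $k\geq 1$, possibly with boundary. For an integer $r\geq 1$, denote by ${\cal F}^r$ the Banach space of families $X=\{X_\lambda\}_{\lambda\in B}$ of vector fields on $S^2$ which are of class $C^r$ jointly in the phase variables and parameters. For $r=n+\alpha$ with an integer $n\geq 1$ and $0<\alpha<1$, we denote by ${\cal F}^r$ the space of $C^n$-families with $\alpha$-H\"older derivatives of order $n$, endowed with the H\"older norm. A property is {\em generic} if it holds on a residual set.

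Throughout the paper, $n=[r]$ and
$$m=\left[\frac{n+1}{2}\right].$$
Thus, $m\leq k$ if and only if $r<2k+1$. We fix a chart $x=(x_1,x_2)\in\mathbb R^2$ on the sphere.

\subsection{Focal values.}
We recall Lyapunov's construction in a form which involves only the $n$-jet of the field. Let $\cal P$ be the space of polynomial vector fields of degree at most $n$ that vanish at the origin, and let $P_0(x)=(-x_2,x_1)$. Let $\cal Q$ be the linear span of the monomials of degrees $2,\dots,n+1$. Denote by ${\cal Q}^0\subset\cal Q$ the subspace of polynomials with zero mean on every circle $|x|=const$. Then
$${\cal Q}={\cal Q}^0\oplus \mbox{span}\,(|x|^2,\dots,|x|^{2m}).$$

\noindent{\bf Lemma 1.} {\em For every $P\in\cal P$ close enough to $P_0$ there exist unique $G(P)\in{\cal Q}^0$ and $\ell(P)\in\mathbb R^m$ such that the function $H=\frac12|x|^2+G(P)$ satisfies
\begin{equation}\label{lyap}
P\cdot\nabla H=\sum_{i=1}^m\ell_i(P)|x|^{2i}+O(|x|^{n+2}).
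\end{equation}
They depend continuously on $P$. For the field
\begin{equation}\label{model}
P(x)=P_0(x)+\sum_{i=1}^m\lambda_i|x|^{2i-2}x
\end{equation}
we have $G=0$ and $\ell=(\lambda_1,\dots,\lambda_m)$.}\\

{\em Proof.} Let $\pi$ denote the truncation to degree $n+1$. Then (\ref{lyap}) is the linear equation
$$\pi(P\cdot\nabla G)-\sum_{i=1}^m\ell_i|x|^{2i}=-P\cdot x$$
in $\cal Q$. The operator $P_0\cdot\nabla$ is the derivative with respect to the polar angle, so it is invertible on ${\cal Q}^0$. Hence the left-hand side defines an isomorphism ${\cal Q}^0\times\mathbb R^m\to\cal Q$ for $P=P_0$, and therefore for all $P$ close to $P_0$. The last claim is checked by substitution. $\square$\\

We call $\ell_1,\dots,\ell_m$ the {\em focal values}. Note that this list includes the value $\ell_1$ which is responsible for the trace of the linear part.

\subsection{Birth of a pair of cycles.}
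When all $m$ focal values vanish, a perturbation which is small with $n$ derivatives can create cycles.\\

\noindent{\bf Lemma 2.} {\em There exist $\sigma,c\in(0,1)$, a $C^\infty$-function $f:\mathbb R\to\mathbb R$ supported in $\{\sigma\leq|t|\leq6\}$, and a neighborhood ${\cal N}\subset\cal P$ of $P_0$ with the following property. Let $P\in\cal N$ and $\ell(P)=0$. Let $0<a\leq c$ and $aN\geq 1/c$. Then every vector field of the form
\begin{equation}\label{form}
Y(x)=P(x)+aN^{-n}\big[(f(Nx_1),0)+E(Nx)\big],\qquad \|E\|_{C^1(|u|\leq5)}\leq c,
\end{equation}
has a stable and an unstable hyperbolic limit cycle, which lie in the annulus $0<|x|<5/N$ and go around the origin.}\\

{\em Proof.} We first choose $f$. Put
$$M_f(s)=\int_0^{2\pi}f(s\cos\varphi)\cos\varphi\,d\varphi.$$
This transformation takes $t^{2i+1}$ to a positive multiple of $s^{2i+1}$. So there is an odd polynomial $f_0$ such that $M_{f_0}(s)=s(s^2-4)(s^2-9)$. Multiply $f_0$ by a smooth cut-off which is supported in $\{\sigma\leq|t|\leq 6\}$, equals $1$ on $\{2\sigma\leq|t|\leq5\}$, and has derivative $O(1/\sigma)$. Call the result $f$.

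Since $f_0(0)=0$, the $C^1$-norm of $f-f_0$ on $[-5,5]$ is bounded uniformly in $\sigma$. For $s\in[1,4]$, the set of angles where $|s\cos\varphi|\leq2\sigma$ has measure $O(\sigma)$. Therefore, $\|M_f-M_{f_0}\|_{C^1[1,4]}=O(\sigma)$. We fix $\sigma$ so small that $M_f$ has a zero with negative derivative near $s=2$ and a zero with positive derivative near $s=3$.

Now make the rescaling $u=Nx$. The system $\dot x=Y(x)$ takes the form
\begin{equation}\label{resc}
\dot u=P_N(u)+\kappa\big[(f(u_1),0)+E(u)\big],
\end{equation}
where $P_N(u)=NP(u/N)$ and $\kappa=aN^{1-n}$. Let $H_N(u)=N^2H(u/N)$, where $H$ is given by Lemma 1. As $N\geq1$, we have $\kappa\leq c$, and the coefficients of the polynomials $P_N-P_0$ and $H_N-\frac12|u|^2$ do not exceed, in absolute value, those of $P-P_0$ and $G(P)$.

Below, $o(1)$ stands for functions whose $C^1$-norm tends to zero, uniformly for all admissible $P,a,N,E$, as $c\to0$ and $\cal N$ shrinks to $P_0$. Since $\ell(P)=0$, formula (\ref{lyap}) gives
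$$\|P_N\cdot\nabla H_N\|_{C^1(|u|\leq5)}\leq CN^{-n}=\frac{C\kappa}{aN}\leq Cc\kappa.$$
Hence, along the orbits of (\ref{resc}),
$$\frac{d}{dt}H_N=\kappa\,\big(u_1f(u_1)+o(1)\big).$$

In the annulus $\frac12\leq|u|\leq5$, take $s=\sqrt{2H_N}$ and the polar angle $\varphi$ as coordinates. For small $\cal N$ they are uniformly $C^2$-close to the polar ones, and $\dot\varphi=1+o(1)$. Thus, for $1\leq s\leq4$,
$$\frac{ds}{d\varphi}=\kappa\,\big(f(s\cos\varphi)\cos\varphi+o(1)\big).$$
During one turn, the solution as a function of its initial value $s\in[\frac32,\frac72]$ stays $O(\kappa)$-close to the identity in $C^1$. Integrating the equation, we find that the return map is
$$s\mapsto s+\kappa\,\big(M_f(s)+o(1)\big).$$
If $c$ and $\cal N$ are small enough, this map has a fixed point with the multiplier in $(0,1)$ and a fixed point with the multiplier larger than $1$. They give the required cycles. $\square$

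\section{Infinitely many limit cycles in generic families}\label{gen}

Let $k\geq m$. We start by describing the open set of families. Take a chart $\lambda=(\lambda_1,\dots,\lambda_k)$ in the interior of $B$ and a cube $I=[-\delta,\delta]^k$ in it. We choose $\delta<\frac12$ so small that the fields (\ref{model}) lie in the interior of $\cal N$ for all $\lambda\in I$. Let $X^0$ be a $C^\infty$-family which is given by (\ref{model}) for $|x|\leq1$, $\lambda\in I$. We also fix a $C^\infty$-function $\chi(x,\lambda)$, compactly supported in the product of the charts and equal to $1$ on $\{|x|\leq1\}\times I$.

The origin is the only singular point of (\ref{model}), and it is non-degenerate. Therefore, $X^0$ has an open neighborhood ${\cal U}\subset{\cal F}^n$ such that for all $X\in\cal U$ and $\lambda\in I$:
\begin{itemize}
\item the field $X_\lambda$ has a unique singular point $p=p(X,\lambda)$ in the disc $|x|\leq1$, this point is non-degenerate, and $|p|<\delta$;
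\item the Taylor polynomial $P=P(X,\lambda)$ of degree $n$ of the field $x\mapsto X_\lambda(p+x)$ belongs to $\cal N$, and $|\ell_i(P)-\lambda_i|<\delta$ for $i=1,\dots,m$.
\end{itemize}
Both $p$ and $P$ are continuous in $(X,\lambda)$. Put
$$\Lambda(X)=\{\lambda\in I:\ \ell(P(X,\lambda))=0\}.$$
For fixed $\lambda_{m+1},\dots,\lambda_k$, the map $\lambda_i\mapsto\lambda_i-\ell_i(P(X,\lambda))$, $i\leq m$, takes the cube $[-\delta,\delta]^m$ into itself. By the Brouwer theorem, {\em the compact set $\Lambda(X)$ meets every such $m$-dimensional slice of $I$}. In particular, it is non-empty.\\

\noindent{\bf Theorem 1.} {\em Let $r$ be an integer, $1\leq r\leq2k$. For a generic family $X$ from the open set ${\cal U}\subset{\cal F}^r$, and for every $\lambda$ in the non-empty set $\Lambda(X)$, the field $X_\lambda$ has infinitely many stable and infinitely many unstable hyperbolic limit cycles.}\\

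{\em Proof.} Here $n=r$ and $m\leq k$. Denote by ${\cal U}_j$ the set of $X\in\cal U$ such that, for every $\lambda\in\Lambda(X)$, the field $X_\lambda$ has a stable and an unstable hyperbolic cycle which go around $p(X,\lambda)$ and lie in its open $1/j$-neighborhood.

The set ${\cal U}_j$ is open. Indeed, suppose that families $X^i\notin{\cal U}_j$ converge to $X\in{\cal U}_j$, and let $\lambda^i\in\Lambda(X^i)$ be parameter values for which the required pair of cycles is absent. A subsequence of $\lambda^i$ converges to some $\lambda\in\Lambda(X)$. The two hyperbolic cycles of $X_\lambda$ persist under $C^1$-small perturbations, which gives a contradiction.

Let us show that ${\cal U}_j$ is dense in $\cal U$. It is enough to approximate a $C^\infty$-family $X\in\cal U$. For such a family, the first coordinate $p_1(\lambda)$ of the singular point is a $C^\infty$-function on $I$; extend it smoothly to the whole chart. Take any $a\in(0,c]$ and put
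$$\tilde X_\lambda(x)=X_\lambda(x)+\chi(x,\lambda)\,aN^{-n}\big(f(N(x_1-p_1(\lambda))),\,0\big).$$
The $C^n$-norm of $\tilde X-X$, with respect to both $x$ and $\lambda$, is at most $Ca$, where $C$ does not depend on $a$ or on $N\geq1$. So $\tilde X$ lies in $\cal U$ and is as close to $X$ as we wish if $a$ is small.

Since $f$ vanishes near zero, the perturbation vanishes near the singular point. Thus $p$, $P$ and the set $\Lambda$ are the same for $\tilde X$ and for $X$. For $\lambda\in\Lambda(X)$ and large $N$, the field $\tilde X_\lambda(p+x)$ has the form (\ref{form}) with
$$E(u)=a^{-1}N^n\big(X_\lambda(p+u/N)-P(u/N)\big).$$
By the Taylor formula, $\|E\|_{C^1(|u|\leq5)}\leq C/(aN)$ uniformly in $\lambda$. Keeping $a$ fixed and taking $N$ large, we can apply Lemma 2 for all $\lambda\in\Lambda(X)$ at once. This gives $\tilde X\in{\cal U}_j$.

Thus $\bigcap_j{\cal U}_j$ is residual in $\cal U$. For $X$ in this set and $\lambda\in\Lambda(X)$, every neighborhood of $p$ contains a stable and an unstable hyperbolic cycle. Each cycle is at a positive distance from $p$, so there are infinitely many of both kinds. $\square$\\

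\textbf{Remark.} The construction is local, so the theorem holds on every surface. Note also that a slightly enlarged disc bounded by a stable cycle is an absorbing domain for the flow, and an unstable cycle gives an absorbing domain for the reversed flow. So the focus $p$ is a reversible core in the sense of \cite{GT17}.

\section{Persistence of infinitely many cycles}\label{rob}

The residual set in Theorem 1 is obtained by attaching each new perturbation to the current position of the focus. If one more parameter is available, we can make all the perturbations in advance and use this parameter to move them to the focus.

By a {\em modulus} we mean a positive non-decreasing function $\omega(t)$, $t>0$, such that $\omega(t)\to0$ and $\omega(t)/t\to\infty$ as $t\to0$.\\

\noindent{\bf Lemma 3.} {\em Let $k\geq m+1$. There exists $\varepsilon>0$ such that for every modulus $\omega$ there is a family $X^\omega\in{\cal F}^n$ with the following property. If $Z\in{\cal F}^n$ satisfies
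\begin{equation}\label{noise}
\|Z\|_{C^n}\leq\varepsilon,\qquad \|D_x^nZ_\lambda(x)-D_x^nZ_\lambda(x')\|\leq\varepsilon\,\omega(|x-x'|)
\end{equation}
for all $\lambda\in I$ and all $x\neq x'$ in the closed unit disc, then some field of the family $X^\omega+Z$ has infinitely many hyperbolic limit cycles. If $\omega(t)=t^\alpha$ with $0<\alpha<1$, then $X^\omega\in{\cal F}^{n+\alpha}$.}\\

{\em Proof.} Choose a sequence $N_j\geq10$, $j\geq1$, which grows so fast that
$$N_{j+1}\geq7N_j/\sigma,\qquad a_{j+1}/a_j\to0,\qquad\mbox{where } a_j=\omega(5/N_j).$$
Then $a_j\to0$ and $a_jN_j\to\infty$. Put
$$w(t)=\sum_{j\geq1}a_jN_j^{-n}f(N_jt).$$
The terms of this sum have disjoint supports, and the $C^n$-norm of the $j$-th term is $O(a_j)$. Hence $w\in C^n$, its $n$-jet at zero vanishes, and $\|w\|_{C^n}=O(a_1)$. If $\omega(t)=t^\alpha$, the functions $a_jf^{(n)}(N_jt)$ have uniformly bounded $\alpha$-H\"older constants. As their supports are disjoint, $w\in C^{n+\alpha}$ in this case.

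Denote $\mu=\lambda_{m+1}$ and define
$$X^\omega_\lambda(x)=X^0_\lambda(x)+\chi(x,\lambda)\,\big(w(x_1-\mu),\,0\big).$$
Let $\varepsilon$ be so small that the closed $2\varepsilon$-ball around $X^0$ lies in $\cal U$. Take $N_1$ so large that $\|X^\omega-X^0\|_{C^n}\leq\varepsilon$. Then $X=X^\omega+Z\in\cal U$.

Set $\lambda_i=0$ for $i>m+1$. By the definition of $\cal U$, the continuous map
$$\lambda_i\mapsto\lambda_i-\ell_i(P(X,\lambda))\quad(i\leq m),\qquad \mu\mapsto p_1(X,\lambda)$$
takes $[-\delta,\delta]^{m+1}$ into itself, so it has a fixed point. At this parameter value, $\ell(P)=0$ and $p_1=\mu$. The field $X^0_\lambda$ is a polynomial of degree at most $n$ in the unit disc, and the $n$-jet of $w$ vanishes at zero. Therefore,
$$X_\lambda(p+x)=P(x)+(w(x_1),0)+R(x),$$
where $R$ is the remainder of the degree $n$ Taylor expansion of $Z_\lambda$ at $p$.

In the disc $|x|\leq5/N_j$, the terms of $w$ with numbers $i<j$ vanish. So the field has the form (\ref{form}) there, with $a=a_j$, $N=N_j$ and
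$$E(u)=\sum_{i>j}\frac{a_i}{a_j}\Big(\frac{N_j}{N_i}\Big)^n\Big(f\big(\tfrac{N_i}{N_j}u_1\big),\,0\Big)+a_j^{-1}N_j^n\,R(u/N_j).$$
Since $n\geq1$ and the supports are disjoint, the $C^1$-norm of the sum is $O(a_{j+1}/a_j)$. By (\ref{noise}), the $n$-th derivative of the last term is bounded by $\varepsilon$ for $|u|\leq5$, and its $n$-jet vanishes at $u=0$. Thus its $C^1$-norm is at most $C\varepsilon$, where $C$ depends only on $n$.

We may assume that $C\varepsilon\leq c/2$. Then Lemma 2 applies for all large $j$, and it gives hyperbolic cycles in every neighborhood of $p$. $\square$\\

Recall \cite{HSY92} that a subset of a Banach space is {\em prevalent} if its complement is contained in a Borel set all of whose translates are null for some compactly supported Borel probability measure.\\

\noindent{\bf Theorem 2.} {\em Let $1\leq r<2k-1$, and let ${\cal G}\subset{\cal F}^r$ be the set of families in which every field has finitely many limit cycles. If $r$ is not an integer, then the complement of $\cal G$ contains a non-empty open set. If $r$ is an integer, then $\cal G$ is not prevalent.}\\

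{\em Proof.} The condition on $r$ means that $k\geq m+1$. If $r=n+\alpha$, apply Lemma 3 with $\omega(t)=t^\alpha$. Conditions (\ref{noise}) hold for all $Z$ from a small ball in ${\cal F}^r$, which proves the first claim.

Let $r=n$, and let $\nu$ be any compactly supported Borel probability measure on ${\cal F}^n$. Take a compact set $K$ of diameter at most $\varepsilon$ with $\nu(K)>0$, and a point $Y\in K$. The $n$-th derivatives of the families $Z\in K-Y$ are equicontinuous. Let $\eta(t)$ be their common non-decreasing modulus of continuity on $\{|x|\leq1\}\times I$.

Then (\ref{noise}) holds for all $Z\in K-Y$ with $\omega(t)=\sqrt t+\eta(t)/\varepsilon$. By Lemma 3, the set $K+(X^\omega-Y)$ does not meet $\cal G$. So a translate of the complement of $\cal G$ contains a set of positive $\nu$-measure. As $\nu$ is arbitrary, $\cal G$ is not prevalent. $\square$

\section{The threshold $r=2k+1$}\label{thr}

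We now show that the mechanism of Theorem 1 stops working exactly at $r=2k+1$. By a {\em focus} we mean here any singular point with non-real eigenvalues. The {\em displacement function} of a focus or of a closed orbit is the difference between its return map and the identity. We use the following classical consequence of the transversality theorem (see \cite{Ta73,AAIS,Ro98}):
\begin{itemize}
\item {\em in a generic $k$-parameter $C^\infty$-family, the displacement function of every focus has a zero of order at most $2k+1$, and that of every closed orbit has a zero of order at most $k+1$.}
\end{itemize}

\noindent{\bf Theorem 3.} {\em Let $r\geq2k+1$ be an integer. For a generic $X\in{\cal F}^r$ and every $\lambda\in B$, a $C^r$-small perturbation of $X_\lambda$ has at most $k$ closed orbits near a given focus of $X_\lambda$, and at most $k+1$ closed orbits near a given closed orbit of $X_\lambda$.}\\

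{\em Proof.} We first check that the return map near a focus of a $C^r$-field $Y$ is of class $C^r$. Shift the focus to the origin and write $x=\rho e$, where $e=(\cos\varphi,\sin\varphi)$ and $\rho$ may have either sign. The functions $A=Y(\rho e)\cdot e$ and $A^\perp=Y(\rho e)\cdot e^\perp$ are $C^r$ and vanish at $\rho=0$. The orbits satisfy
$$\frac{d\rho}{d\varphi}=\frac{A}{b},\qquad b=\frac{A^\perp}{\rho},$$
where $b$ is $C^{r-1}$ and does not vanish for small $\rho$.

For $\rho\neq0$, the only term of $\partial_\rho^r(A/b)$ which contains $\partial_\rho^rb$ is $-(A/\rho)\,b^{-2}\rho\,\partial_\rho^rb$. It extends continuously to $\rho=0$, because
$$\rho\,\partial_\rho^rb=\partial_\rho^rA^\perp-r\,\partial_\rho^{r-1}b.$$
Thus the derivatives of $A/b$ with respect to $\rho$, up to order $r$, are continuous in $(\rho,\varphi,Y)$. Hence the return map is $C^r$ and depends continuously on $Y$ in the $C^r$-topology. The same is obviously true near a closed orbit.

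By the Rolle theorem, a zero of order $q\leq r$ of the displacement function gives at most $q$ zeros after a $C^r$-small perturbation. Near a focus, one zero is $\rho=0$, and each closed orbit gives two more. So it remains to show that the above bounds on the orders hold for generic $X\in{\cal F}^r$.

Let ${\cal E}_T$ be the set of families where the bounds fail at a focus whose eigenvalues have imaginary parts of absolute value at least $1/T$, or at a closed orbit of period at most $T$ along which the speed is at least $1/T$. By the compactness of $B\times S^2$ and the continuity just established, ${\cal E}_T$ is closed in ${\cal F}^r$. It contains no generic $C^\infty$-family, so it is nowhere dense. Therefore the complement of $\bigcup_{T\in\mathbb N}{\cal E}_T$ is residual. $\square$\\

For one-parameter families we can go further by using the Sotomayor theorem \cite{So74} (see also \cite{AAIS}). We need the following part of it.
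\begin{itemize}
\item {\em For a dense set of one-parameter $C^\infty$-families on $S^2$, each field has at most one degeneracy, i.e., a non-hyperbolic singular point, a non-hyperbolic closed orbit, or a saddle connection. A non-hyperbolic singular point is either a focus whose displacement function has a zero of order $3$, or a quadratic saddle-node such that no boundary separatrix of its hyperbolic sectors is a separatrix of a saddle. A non-hyperbolic closed orbit is double. If a saddle connection is a loop, then the divergence at the saddle is non-zero.}
\end{itemize}

\noindent{\bf Theorem 4.} {\em Let $k=1$, and let $r\geq1$ be an integer. The number of limit cycles is uniformly bounded in a generic family from ${\cal F}^r$ if and only if $r\geq3$.}\\

{\em Proof.} For $r\leq2$ the boundedness fails by Theorem 1. Let $r\geq3$, and let $Y$ be a field from a Sotomayor family. We show that the number of closed orbits is bounded in a $C^3$-neighborhood of $Y$. By the compactness of $B$, this gives the boundedness on an open and dense subset of ${\cal F}^r$.

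We start with the possible Hausdorff limits $\Gamma$ of closed orbits $\gamma_i$ of fields $Y_i\to Y$. A closed orbit on the sphere meets a transversal segment at most once, hence so does $\Gamma$. By the Poincar\'e--Bendixson theory (see \cite{Ro98}), $\Gamma$ is a singular point, a closed orbit, or a union of singular points and orbits connecting them.

If $\Gamma$ is a point, then it is not a saddle, because $\gamma_i$ has index $1$. The divergence at $\Gamma$ vanishes by the Bendixson criterion. So $\Gamma$ is a non-hyperbolic focus.

Consider the third case. Here $\Gamma$ contains no sinks or sources, hyperbolic or not, since they have arbitrarily small absorbing neighborhoods for one of the time directions. Every singular point of $\Gamma$ has an incoming and an outgoing orbit in $\Gamma$. If $\Gamma$ contains only saddles, it follows that $\Gamma$ is a saddle loop. If it contains a saddle-node, reverse time, if necessary, so that only one orbit leaves this point. No saddle can then have an incoming orbit in $\Gamma$, so $\Gamma$ is a loop of the saddle-node.

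Either way, $\Gamma$ is a loop through one singular point $q$, and $\mbox{div}\,Y(q)\neq0$. The orbits $\gamma_i$ spend a bounded time outside any fixed neighborhood of $q$, while their periods tend to infinity. So for large $i$ the integral of $\mbox{div}\,Y_i$ over $\gamma_i$ has the sign of $\mbox{div}\,Y(q)$. Thus {\em $\gamma_i$ is hyperbolic, and its stability is determined by $q$}.

Now suppose that the number of closed orbits of $Y_i$ tends to infinity. The number of singular points of $Y_i$ is bounded, and each closed orbit divides them into two non-empty groups. The space of closed subsets of $S^2$ is compact. Hence, passing to a subsequence, we find unboundedly many closed orbits of $Y_i$ which define the same division and converge to the same set $\Gamma$. By the Rolle argument from the proof of Theorem 3, $\Gamma$ is neither a focus nor a closed orbit. So it is a loop through a point $q$.

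Two of the chosen orbits bound a closed annulus $D_i$ without singular points. They cross a transversal at a regular point $z\in\Gamma$, and the segment between the crossings shrinks to $z$. Every closed orbit in $D_i$ goes around the annulus, so it meets this segment. Hence every limit of such orbits contains $z$, and is therefore a loop through $q$.

It follows that, for large $i$, all closed orbits in $D_i$, including the two boundary ones, are hyperbolic and have the same stability. This is impossible in an invariant annulus without singular points, by the Poincar\'e--Bendixson theorem. $\square$

\end{document}
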